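\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\lb}[2]{[{#1}\,{}_\lambda\,{#2}]}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

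\begin{document}

\title{The critical level for non-reductive gauge algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mixed BF theory has a one-loop exact quantization, whose boundary operators form a current algebra at the critical level. For a reductive gauge algebra, the Feigin--Frenkel theorem describes the center of this vertex algebra. We extend that theorem to every algebraic Lie algebra without proper semi-invariants: once a single invariant polynomial is inverted, every classical invariant has a central quantization. No inversion is needed when the null cone contains a suitable regular point. As a consequence, we solve Vinberg's quantization problem for every algebraic Lie algebra and a generic shift, and we quantize the corresponding Gaudin models.
\end{abstract}

\tableofcontents

The large center of a current algebra at the critical level does not depend on the gauge algebra being reductive. This paper makes that statement precise and proves it.

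Our starting point is the work of Gwilliam and Williams \cite{GW} on the BF theory on $\CC\times\RR$ that is holomorphic in one factor and topological in the other. They show that its quantization stops at one loop, and that a chiral boundary condition shifts the level by a multiple of the Killing form. They expect the shift to be the critical level, and they suggest that this theory explains why the critical level is special. For simple $\g$ the shift has since been computed \cite{GWB}. Neither the BF action nor the count of loops uses reductivity. On the other hand, one-loop exactness concerns the action, and says nothing about composite operators. It is therefore natural to ask whether the gauge-invariant composite operators survive quantization for a general $\g$.

Algebraically, the question is the following. Let $V$ be the affine vertex algebra of $\g$ at level $-\frac12\tr(\ad\cdot\ad)$. Is every $\g[t]$-invariant in $\gr V$ the symbol of a central element of $V$? For reductive $\g$ this is the Feigin--Frenkel theorem. For general $\g$ it would be a chiral form of Duflo's theorem on the center of $U(\g)$.

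Our main result, Theorem~\ref{thm:main}, says that the answer is yes after inverting one invariant polynomial, for every algebraic Lie algebra without proper semi-invariants. This class includes all perfect and all nilpotent Lie algebras, and every algebraic Lie algebra has a canonical ideal in it that carries all of its semi-invariants. We do not assume that the invariants are freely, or even finitely, generated. Theorem~\ref{thm:strict} removes the denominator under a hypothesis modeled on Kostant's regular nilpotent element.

The denominator is harmless in the main application. Vinberg \cite{Vin} asked whether the Poisson-commutative subalgebras of $\Sym(\g)$ obtained by shifting the argument of invariants lift to commutative subalgebras of $U(\g)$. Theorem~\ref{thm:vinberg} shows that they do, for every algebraic Lie algebra and every shift outside a hypersurface.

The proof avoids all higher loops. We repeatedly turn the currents of an abelian ideal into functions that may be inverted. At each step the remaining currents are linear in the original ones, so only double contractions occur, and we compute these exactly. The process ends with a $\beta\gamma$ system and a reductive current algebra, whose level turns out to be critical again.

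\subsection*{Comparison with other work}

The reductive case is due to Feigin and Frenkel \cite{FF,Fre}, and we use it as an input. Beyond it, the results we know concern particular families. Arakawa and Premet \cite{AP} treat centralizers of nilpotent elements that have well-behaved invariants, by degenerating affine $W$-algebras. Molev gives explicit generators for centralizers and Takiff algebras in type $A$ \cite{Mol1,Mol2}. Vinberg's problem was solved for reductive $\g$ by Rybnikov \cite{Ryb} and by Feigin, Frenkel and Toledano Laredo \cite{FFT}, and for those centralizers in \cite{AP}. We follow their method of passing from the center to $U(\g)$. We know of no earlier result on either problem for a general Lie algebra.

Induction on abelian ideals, ending at a Heisenberg algebra, is a classical tool in the orbit method \cite{Dix,Duf}. Sadetov \cite{Sad} used it to construct complete Poisson-commutative families, and Yakimova \cite{Yak} used it to construct commutative subalgebras of $U(\g)$ of maximal transcendence degree. Those constructions do not aim to lift the shifts of invariants. The double contractions in Section~\ref{sec:formulas} are an instance of the anomaly of a vertex algebroid \cite{GMS,BD}. What is new is that the induction can be run inside $V$, and that it preserves the critical level.

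\section{The critical current algebra and its center}

\subsection{From BF theory to the center}

The fields of mixed BF theory are a partial connection $\alpha$ with values in $\g$ and a field $\beta$ with values in $\g^*$. The action is
\[
\int\Big\langle \beta,\ (\bar\partial+d_t)\alpha+\tfrac12[\alpha,\alpha]\Big\rangle .
\]
Its vertex has one $\beta$-leg, which is why connected graphs have at most one loop. The gauge-invariant local operators built from $\beta$ are the differential polynomials in $\beta$ that are invariant under holomorphic gauge transformations. Such an operator has many $\beta$-legs, so it supports graphs with many loops.

On a boundary where $\alpha=0$, the components of $\beta$ become currents. A bulk operator brought to the boundary has regular operator products with all boundary operators \cite{CDG}. Quantizing a gauge-invariant operator should thus produce a central element of the current algebra with a prescribed symbol. This is our motivation only. No field theory is used below.

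\subsection{The statement}

Throughout, $\g$ is the Lie algebra of a connected linear algebraic group $G$ over $\CC$, with basis $(e_i)$. Put $\kappa(x,y)=-\frac12\tr(\ad x\,\ad y)$. Let $V$ be the vertex algebra freely generated by $\g$, in weight one, with
\[
\lb{x}{y}=[x,y]+\lambda\,\kappa(x,y).
\]
The modes $x_{(n)}$ with $n\ge0$ give an action of $\g[t]$, and the center of $V$ is $\fz=V^{\g[t]}$.

The PBW filtration has associated graded $J=\gr V$, the algebra of differential polynomials on $\g$. It is graded by weight and by degree, and it contains $S=\Sym(\g)=\CC[\g^*]$. The symbols of central elements span a differential subalgebra $\gr\fz\subset J^{\g[t]}$.

For any vertex algebra $A$ we write $\bar A=A/A_{(-2)}A$ for its Poisson algebra, and $\bar v$ for the class of $v$. Thus $\bar V=S$. If $v\in V$ has weight $d$ and $\bar v\neq0$, then $\bar v$ has degree $d$ and is the symbol of $v$.

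\begin{thm}[Feigin--Frenkel \cite{FF,Fre}]\label{thm:FF}
If $\g$ is reductive, then $\gr\fz=J^{\g[t]}$. In particular every element of $S^\g$ equals $\bar v$ for some $v\in\fz$.
\end{thm}

A \emph{semi-invariant} is an element of $S$ that spans a $\g$-stable line. It is \emph{proper} if it is not invariant.

\begin{thm}\label{thm:main}
Suppose that $\g$ has no proper semi-invariants. Then there is a nonzero homogeneous $p\in S^\g\cap\gr\fz$ such that
\[
(\gr\fz)[p^{-1}]=J^{\g[t]}[p^{-1}].
\]
\end{thm}

\begin{rmk}\label{rmk:trunc}
For any algebraic $\g$, let $\g_\Lambda$ be the common kernel of the weights of all semi-invariants. This \emph{canonical truncation} is an algebraic ideal without proper semi-invariants, and $\Sym(\g_\Lambda)^{\g_\Lambda}$ is the span of the semi-invariants of $\g$; see \cite{OV} and the references there. So the theorem always applies to $\g_\Lambda$.
\end{rmk}

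The substance of the theorem is the next statement, which we prove in Section~\ref{sec:proof}.

\begin{prp}\label{prp:lift}
Suppose that $\g$ has no proper semi-invariants, and let $H_1,\dots,H_k\in S^\g$ be homogeneous. There is a nonzero homogeneous $P\in S^\g$ such that $P,PH_1,\dots,PH_k$ all lie in $\gr\fz$.
\end{prp}

\subsection{The classical invariants}\label{sec:classical}

Let $\g$ act by derivations on a ring of functions $B$. For $z=\sum f^ie_i\in B\otimes\g$ and $\varphi\in B$, write $z(\varphi)=\sum f^ie_i(\varphi)$. For $n\ge0$ put
\[
z[n]=\sum_i\sum_{k\ge0}\frac{\partial^kf^i}{k!}\,(e_i)_{(n+k)} .
\]
On jets of functions, $e_{(n)}$ sends $\partial^k\varphi/k!$ to $\partial^{k-n}e(\varphi)/(k-n)!$, which is read as zero if $k<n$. By the Leibniz rule,
\begin{equation}\label{eq:zn}
z[n]\,\frac{\partial^k\varphi}{k!}=\frac{\partial^{k-n}z(\varphi)}{(k-n)!}.
\end{equation}

Let $r$ be the index of $\g$, that is, the codimension of a generic coadjoint orbit. A point is \emph{regular} if its orbit has codimension $r$. Suppose that $F_1,\dots,F_r\in S^\g$ have independent differentials at a point $\xi$. Complete them to local coordinates by $y_1,\dots,y_m\in\g$. Then
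\begin{equation}\label{eq:coords}
\cO_\xi\otimes_SJ=\cO_\xi[\partial^kF_i,\ \partial^ky_j : k\geq1].
\end{equation}
If $\xi$ is also regular, there are $z_j\in\cO_\xi\otimes\g$ with $z_j(y_i)=\delta_{ij}$. By \eqref{eq:zn}, the operator $z_j[n]$ is then the partial derivative with respect to $\partial^ny_j/n!$. These coordinates are standard in the study of jets of invariants; compare \cite{RT}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{prp:lift}]
The numerator and denominator of a rational invariant are semi-invariants, hence invariants. By Rosenlicht's theorem, $S^\g$ therefore has transcendence degree $r$. Choose algebraically independent homogeneous invariants $F_1,\dots,F_r$. The greatest common divisor $\Delta$ of the coefficients of $dF_1\wedge\dots\wedge dF_r$ is a homogeneous semi-invariant, so it is invariant.

Working at a generic $\xi$, we see that an element of $J^{\g[t]}$ is a polynomial in the $\partial^kF_i$, $k\geq 1$, whose coefficients are rational invariants. By \eqref{eq:coords} these coefficients are regular wherever the $dF_i$ are independent. Hence
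\[
J^{\g[t]}\subset S^\g[\Delta^{-1}][\partial^kF_i : k\ge1].
\]

Let $S_0\subset S^\g$ be a finitely generated graded subalgebra with the same fraction field. By generic flatness, $S[f^{-1}]$ is faithfully flat over $S_0[f^{-1}]$ for some homogeneous $f\in S_0$. Then $S^\g\subset S[f^{-1}]\cap\Frac S_0=S_0[f^{-1}]$.

Apply Proposition~\ref{prp:lift} to $f$, $\Delta$ and the generators of $S_0$, and put $p=P\cdot Pf\cdot P\Delta$. The algebra $(\gr\fz)[p^{-1}]$ contains $S^\g$ and $\Delta^{-1}$, and it is closed under $\partial$. So it contains $J^{\g[t]}$.
\end{proof}

\section{Currents with variable coefficients}\label{sec:formulas}

In this section we set up the two tools for the induction. One is localization, and the other is an exact formula for the operator product of currents whose coefficients are functions.

\subsection{Localization}

Let $B$ be a smooth domain, essentially of finite type over $\CC$. Its jet algebra $JB$ is a commutative vertex algebra, graded by the number of derivatives. The part with one derivative is the module $\Omega_B$ of one-forms.

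\begin{dfn}
A vertex algebra $A\supset JB$ is \emph{free over $B$ on $y_1,\dots,y_l$} if:
\begin{enumerate}
\item $\lb{y_i}{\varphi}\in B$ for $\varphi\in B$, and $\lb{y_i}{y_j}\in\sum_kB_{(-1)}y_k+JB[\lambda]$;
\item every element of $A$ is uniquely a finite sum $\sum_m(\varphi_m)_{(-1)}m$, where $\varphi_m\in JB$ and $m$ runs over the ordered monomials in the $(y_i)_{(-n)}$, $n\geq1$, applied to the vacuum.
\end{enumerate}
\end{dfn}

The \emph{length} of $m$ is its number of factors. Modulo terms of smaller length, the normally ordered product is the product in the commutative ring $JB[\partial^ky_i]$. Also $\bar A=B[y_1,\dots,y_l]$.

All the products in $A$ are given by bidifferential operators in the coefficients $\varphi_m$. Such operators, and the identities among them, extend uniquely along a localization or a finite extension of fields $B\subset B'$. We thus obtain a vertex algebra $A'\supset A$ that is free over $B'$ on the same elements. Automorphisms of $A$ that preserve $B$ extend to a localization. This is the usual way in which chiral differential operators are made into sheaves \cite{MSV,GMS}.

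\begin{lmm}\label{lmm:denominator}
Let $B$ be a polynomial ring over a finitely generated field, and let $B'=\Frac B$. If $v\in A'$ commutes with $JB'$, then $I(v)=\{q\in B: q_{(-1)}v\in A\}$ is a nonzero principal ideal.
\end{lmm}

\begin{proof}
The product $\varphi_{(-1)}v$ is associative in $\varphi\in JB'$, because $v$ commutes with $JB'$. So $I(v)$ is an ideal. Clearing the denominators of the longest terms, then of the next longest, and so on, shows that it is nonzero.

Suppose that $w\in A'$ and that $q_{(-1)}w$ and $q'_{(-1)}w$ lie in $A$, with $q,q'$ coprime. Since $JB$ is a free $B$-module, the coefficients of the longest terms of $w$ lie in $JB$. Subtracting these terms and inducting on length gives $w\in A$. It follows that $I(v)$ is closed under greatest common divisors, so it is principal.
\end{proof}

\subsection{The isotropy currents}

Let $K$ be the function field of an irreducible $G$-variety. Let $A$ be a vertex algebra with a $G$-action that contains $V$ and $JK$ equivariantly, with
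\[
\lb{e}{\varphi}=e(\varphi)\qquad(e\in\g,\ \varphi\in K).
\]
Write $\g_K=K\otimes\g$. The Lie algebra of the stabilizer of the generic point is
\[
\fb=\{x\in\g_K: x(\varphi)=0\text{ for all }\varphi\in K\}.
\]
Let $\fn\subset\fb$ be the Lie algebra of the unipotent radical of that stabilizer. Both are $G$-stable. The infinitesimal action on $x=\sum f^ie_i$ is $e\cdot x=\sum e(f^i)e_i+[e,x]$, and we extend $z\cdot x$ linearly to $z\in\g_K$.

For $x=\sum f^ie_i\in\fb$ define $K$-linear endomorphisms of $\g_K$ by
\[
D_x(z)=\sum z(f^i)e_i,\qquad \Theta_x=\ad x-D_x,\qquad N_x=\tfrac12\ad x-D_x .
\]
Then $D_x$ kills $\fb$, while $\Theta_xz=-z\cdot x$ lies in $\fb$. Consequently
\begin{equation}\label{eq:matrices}
D_x\Theta_y=0,\qquad \Theta_x|_\fb=\ad x,\qquad [\Theta_x,\Theta_y]=\Theta_{[x,y]},\qquad \tr D_x=\tr_{\g_K/\fb}(\ad x).
\end{equation}
The third identity is the statement that $z\cdot$ is a derivation of the bracket.

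Fix a $G$-stable flag in $\g_K$ that contains $\fb$ and is strictly lowered by $\ad\fn$. One is obtained by repeatedly taking $\fn$-invariants in $\fb$ and in $\g_K/\fb$. Choose a connection $\nabla=\partial+\Gamma$ preserving the flag, where $\Gamma\in\Omega_K\otimes\End\g_K$.

\begin{dfn}
For $x=\sum f^ie_i\in\fb$, put
\[
\wh x=\sum f^i_{(-1)}e_i,\qquad \wt x=\wh x+\partial(\tr D_x)+\tr(N_x\Gamma).
\]
\end{dfn}

For $M=\fb$ or $M=\g_K/\fb$, with the induced connection, write
\[
T_M(x,y)=\lambda\tr_M(\ad x\,\ad y)+\tr_M\big((\nabla\ad x)\ad y\big).
\]
It vanishes if $x$ or $y$ lies in $\fn$.

\begin{prp}\label{prp:ope}
Let $x,y\in\fb$ and $\varphi\in K$.
\begin{enumerate}
\item[(a)] The field $\wt x$ commutes with $JK$, and $\wt{\varphi x}=\varphi_{(-1)}\wt x$. If $w$ commutes with $JK$, then $\wt x_{(n)}w=x[n]w$ for $n\ge0$.
\item[(b)] We have
\[
\lb{\wt x}{\wt y}=\wt{[x,y]}+\tfrac12\big(T_{\g_K/\fb}(x,y)-T_\fb(x,y)\big).
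\]
\item[(c)] If $x\in\fn$, then $\wt x$ is unchanged when $\nabla$ is replaced by a connection preserving any flag that $N_x$ strictly lowers. On $\fn$ the map $x\mapsto\wt x$ is $G$-equivariant, and $\lb{e}{\wt x}=\wt{e\cdot x}$ for $e\in\g$.
\end{enumerate}
\end{prp}

\begin{proof}
We have $[e_{(n)},f_{(-1)}]=e(f)_{(n-1)}$ and $f_{(0)}e=-e(f)$. Hence $e_{(0)}\wh x=\wh{e\cdot x}$, the vectors $e_{(n)}\wh x$ vanish for $n\geq2$, and
\begin{equation}\label{eq:e1}
e_{(1)}\wh x=-\sum e_i(e(f^i))+\kappa(e,x)=-e(\tr D_x)+\tr(D_x\ad e)+\kappa(e,x).
\end{equation}
Quasi-associativity of the normally ordered product gives
\begin{equation}\label{eq:assoc}
\wh{\varphi x}=\varphi_{(-1)}\wh x-\partial\varphi\,\tr D_x-\sum\partial f^i\,e_i(\varphi).
\end{equation}

(a) If $w$ commutes with $JK$, the formula for the modes of a normally ordered product reduces to $\wh x_{(n)}w=x[n]w$ for $n\geq0$. Taking $w\in K$ shows that $\wh x$ commutes with $JK$. The same statements hold for $\wt x$, since $\wt x-\wh x\in\Omega_K$.

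Next, $D_{\varphi x}(z)=\varphi D_x(z)+z(\varphi)x$. Together with \eqref{eq:assoc}, this gives
\[
\wt{\varphi x}-\varphi_{(-1)}\wt x=-(\partial x+\Gamma x)(\varphi).
\]
The right side vanishes because $\nabla x\in\Omega_K\otimes\fb$.

(b) By (a) and \eqref{eq:e1}, $\wh x_{(1)}\wh y=\tr(D_y\ad x)+\kappa(x,y)$, and higher products vanish. Also
\[
\wh x_{(0)}\wh y=\sum f^i_{(-1)}\wh{e_i\cdot y}+\sum\partial f^i\,(e_i)_{(1)}\wh y .
\]
Apply \eqref{eq:assoc} to the first sum, using $e_i\cdot y=-\Theta_ye_i$ and $\tr D_{e_i\cdot y}=e_i(\tr D_y)$. Apply \eqref{eq:e1} to the second. The terms containing $e_i(\tr D_y)$ cancel, leaving
\[
\wh x_{(0)}\wh y=\wh{[x,y]}-\tr(D_x\,\partial\Theta_y)+\tr(D_y\,\partial\ad x)+\kappa(\partial x,y).
\]
Since $D_x\Theta_y=0$, we have $-\tr(D_x\,\partial\Theta_y)=\tr(\partial D_x\,\Theta_y)$. The two products therefore combine into
\[
\lb{\wh x}{\wh y}=\wh{[x,y]}+\tfrac12\tr\big((\lambda\ad x+\partial\ad x)\ad y\big)-\tr\big((\lambda\Theta_x+\partial\Theta_x)\Theta_y\big).
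\]
For matrices $X,Y$ we have $\tr(\partial X\,Y)=\tr(\nabla X\,Y)-\tr(\Gamma[X,Y])$. By \eqref{eq:matrices}, rewriting both traces in terms of $\nabla$ produces the extra term $\tr(\Gamma N_{[x,y]})$. As $\tr D_{[x,y]}=0$, this term turns $\wh{[x,y]}$ into $\wt{[x,y]}$. The first trace becomes $\frac12(T_{\g_K/\fb}+T_\fb)$. The second becomes $T_\fb$, because $\Theta_x$ has image in $\fb$. Finally $\lb{\wt x}{\wt y}=\lb{\wh x}{\wh y}$ by (a).

(c) For $x\in\fn$, both $\ad x$ and $\Theta_x$ strictly lower our flag, so $N_x$ does too, and $\tr D_x=0$. If $N_x$ strictly lowers a flag, then $\tr(N_x\Gamma)$ is the same for all connections preserving that flag. Any two flags have a common adapted basis, so some connection preserves both. This proves independence of the choices, and equivariance follows.

The mode $e_{(1)}$ acts on one-forms as contraction with $e$. So \eqref{eq:e1} gives
\[
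e_{(1)}\wt x=\tr\big(N_x(\Gamma(e)-\ad e)\big).
\]
The operator $\Gamma(e)-\ad e$ is the difference of $\nabla_e$ and $e\cdot$, and both preserve our flag. Hence the trace vanishes.
\end{proof}

Parts (a) and (b), and the independence in (c), use only the action of $\g$. They therefore remain true after a finite extension of $K$.

\section{There are no generic obstructions}\label{sec:proof}

We now prove Proposition~\ref{prp:lift}. We localize $V$ until only a reductive current algebra and a $\beta\gamma$ system remain. We then construct central elements in the localization and clear their denominators.

\subsection{Absorbing abelian ideals}

For $K$ as above, $\fb$ acts $K$-linearly on $\Omega_K$ by $x\cdot\omega=\sum f^i(e_i)_{(0)}\omega$. Contraction gives a surjection of $\fb$-modules $\Omega_K\to(\g_K/\fb)^*$. Cartan's formula shows that $\fb$ kills its kernel. Therefore
\begin{equation}\label{eq:Omega}
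\tr_{\Omega_K}(xy)=\tr_{\g_K/\fb}(\ad x\,\ad y)\qquad(x,y\in\fb).
\end{equation}

\begin{dfn}
A \emph{stage} consists of $K$ and $A$ as in Section~\ref{sec:formulas}, a $G$-stable $K$-subspace $\fu\subset\fn$, and a $G$-equivariant $K$-linear map $\eta:\fu\to K$, such that:
\begin{enumerate}
\item[(i)] $A$ is free over $K$ on elements of $\g$ that form a basis of $\g_K/\fu$;
\item[(ii)] $\wt u=\eta(u)$ for all $u\in\fu$;
\item[(iii)] the map $S=\bar V\to\bar A$ is a localization;
\item[(iv)] the $\fb$-modules $\Omega_K$ and $\fu$ have the same composition factors.
\end{enumerate}
\end{dfn}

Equivariance implies that $\fu$ is an ideal in $\fb$ and that $\eta([\fb,\fu])=0$. The first stage is $K=\CC$, $A=V$, $\fu=0$. We call a stage \emph{final} if $[\fn,\fn]\subset\fu$ and the form $\eta([\cdot,\cdot])$ on $\fn/\fu$ is nondegenerate.

\begin{lmm}\label{lmm:step}
If a stage is not final, then $A$ is free over a $G$-stable polynomial ring $B\supset K$. Its localization $A'$ at $K'=\Frac B$ is a stage with $\dim\fu$ strictly larger.
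\end{lmm}

\begin{proof}
Consider the nilpotent Lie algebra
\[
\fh=(\fn\oplus K)/\{u-\eta(u):u\in\fu\},
\]
in which $K$ is central. If its center is larger than $K$, let $\fa$ be the center. Otherwise $\fh$ has nilpotency class $c\geq3$, since the stage is not final. In that case let $\fa=K+C^{c-1}\fh$, where $C^j\fh$ is the lower central series with $C^1\fh=\fh$. In both cases $\fa$ is a $G$-stable abelian ideal that strictly contains $K$.

Let $\fu'\supsetneq\fu$ be the preimage of $\fa$ in $\fn$. Then $[\fu',\fu']\subset\ker\eta$. By Proposition~\ref{prp:ope}(b) and (ii), the fields $\wt x$ for $x\in\fu'$ commute with each other and with $JK$. Together with $K$ they generate, under the normally ordered product, a quotient $B$ of
\[
\Sym_K(\fu')/(u-\eta(u):u\in\fu).
\]
In (i) we may replace the generators by a basis of $\fu'/\fu$, lifted by $x\mapsto\wt x$, and by elements of $\g$ forming a basis of $\g_K/\fu'$. Modulo shorter terms this is an invertible linear change of generators. So $B$ is the displayed polynomial ring, and $A$ is free over $B$ on the second group of generators. Here we use Proposition~\ref{prp:ope}(c), which shows that $B$ is $G$-stable and that $\lb{e}{\varphi}=e(\varphi)$ for $\varphi\in B$.

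The field $K'$ is the function field of a $G$-variety, namely the affine bundle of extensions of $\eta$ to $\fu'$. Let $\fb'\subset K'\otimes_K\fb$ be its isotropy algebra. The subspace $K'\otimes_K\fu'$ kills $B$, so it lies in $\fb'$. It is an ideal consisting of nilpotent elements, so it lies in the unipotent radical of $\fb'$.

Define $\eta'(x)=\wt x\in K'$ for $x\in\fu'$, and extend linearly. By Proposition~\ref{prp:ope}(c), $\wt x$ is the same whether it is formed over $K$ or over $K'$. With Proposition~\ref{prp:ope}(a), this gives (ii). Conditions (i) and (iii) hold by construction. Condition (iv) follows from the equivariant exact sequence
\[
0\to K'\otimes_K\Omega_K\to\Omega_{K'}\to K'\otimes_K(\fu'/\fu)\to0.\qedhere
\]
\end{proof}

Since $\dim\fu\le\dim\g$, we obtain a finite chain
\begin{equation}\label{eq:chain}
V=A_0\subset A_1\subset\dots\subset A_s
\end{equation}
whose last stage is final.

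\subsection{The level is still critical}

Until Section~\ref{sec:clear}, we work at the final stage and write $A=A_s$. Let $Z\subset A$ be the space of vectors that commute with $JK$ and with $\wt x$ for all $x\in\fb$. It does not depend on $\nabla$.

Choose $z_1,\dots,z_m\in\g_K$ forming a basis of $\g_K/\fb$, and $\varphi_1,\dots,\varphi_m\in K$, such that $z_i(\varphi_j)=\delta_{ij}$.

\begin{lmm}\label{lmm:final}
Every $F\in S^\g$ equals $\bar v$ for some $v\in Z$.
\end{lmm}

\begin{proof}
We may replace $K$ by a finite Galois extension, since we can average the resulting $v$ over the Galois group.

After such an extension, $\fb=\fr\ltimes\fn$, where $\fr$ is the Lie algebra of a split reductive group. Thus $\fr=K\otimes\fr_0$ with $\fr_0$ reductive over $\CC$, and every representation of that group has a basis in which $\fr_0$ acts by constant matrices. Split the flag $\fr$-equivariantly, choose such a basis in each summand, and let $\nabla$ be the connection for which this basis is flat. Then $\nabla\ad x=0$ for $x\in\fr_0$.

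Let $E$ be an $\fr$-stable complement to $\fu$ in $\fn$. It carries the invariant symplectic form $\omega=\eta([\cdot,\cdot])$. After a further finite extension, $E=K\otimes E_0$ for a complex symplectic representation $E_0$ of $\fr_0$. For $x,y\in\fr_0$ and $a,b\in E_0$, Proposition~\ref{prp:ope}(b) reads
\begin{gather*}
\lb{\wt a}{\wt b}=\omega(a,b),\qquad \lb{\wt x}{\wt a}=\wt{[x,a]},\\
\lb{\wt x}{\wt y}=\wt{[x,y]}+\tfrac\lambda2\big(\tr_{\g_K/\fb}-\tr_\fb\big)(\ad x\,\ad y).
\end{gather*}
By \eqref{eq:Omega} and (iv), the trace forms of $\g_K/\fb$ and $\fu$ agree. As $\fb=\fr\oplus E\oplus\fu$, the currents $\wt x$ have level $-\frac12(\tr_\fr+\tr_E)$.

The fields $\wt a$ generate a $\beta\gamma$ system. It contains the usual quadratic currents $q_x$, which satisfy $\lb{q_x}{\wt a}=\wt{[x,a]}$ and have level $-\frac12\tr_E$. The differences $x^\sharp=\wt x-q_x$ therefore commute with the $\beta\gamma$ system and have level $-\frac12\tr_\fr$. This is the critical level of $\fr_0$.

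The center of the vertex algebra generated by the $x^\sharp$ commutes with $JK$, with the $\beta\gamma$ system, and with $\wt u=\eta(u)$. So it lies in $Z$. By Theorem~\ref{thm:FF}, the image of $Z$ in $\bar A$ contains $K\otimes\Sym(\fr_0^\sharp)^{\fr_0}$.

By (iii), $F$ is Poisson central in $\bar A$. This algebra is a polynomial ring over $K$ in the $z_j$ and a basis of $\fb/\fu$, and $\{\varphi_j,\cdot\}=-\partial/\partial z_j$. Hence $F$ lies in the subalgebra generated by $K$ and $\fb$. That subalgebra is $K\otimes\Sym(E_0)\otimes\Sym(\fr_0^\sharp)$, and its Poisson center is $K\otimes\Sym(\fr_0^\sharp)^{\fr_0}$.
\end{proof}

\subsection{Descent along the orbits}

Vectors in $Z$ are invariant only under the isotropy. We now correct them so that they are invariant under all of $\g[t]$.

\begin{lmm}\label{lmm:descent}
Every $F\in S^\g$ equals $\bar v$ for some $v$ in the center of $A$.
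\end{lmm}

\begin{proof}
The space $Z$ is a $JK$-module containing $JK$. It is stable under $G$. It is also stable under $\g[t]$, since the $e_{(n)}$ with $n\geq 0$ preserve the span of $JK$ and the $\wh x$. The commutator formula shows that $e_{(n)}$ satisfies the Leibniz rule for the $JK$-module structure. By Proposition~\ref{prp:ope}(a),
\begin{equation}\label{eq:isotropy}
x[n]Z=0\qquad(x\in\fb,\ n\geq0).
\end{equation}
Filter $A$ by weight, giving $K$ weight zero and giving $\g$ and $\partial$ weight one. The operator $z[n]$ lowers this filtration by $n$. By (i), each $Z\cap A_{\leq d}$ is finite-dimensional over $K$.

\emph{Step 1: invariance under $t\g[t]$.} Put $w_{j,n}=\partial^n\varphi_j/n!$ for $n\geq1$. By \eqref{eq:zn}, $z_i[n]\,w_{j,k}=\delta_{ij}\delta_{nk}$. By \eqref{eq:isotropy}, any formal $JK$-linear combination of the $e_{(n)}$ with $n\geq1$ acts on $Z$ as a combination of the $z_j[n]$. The coefficients are its values on the $w_{j,n}$. The commutator of $z_i[n]$ and $z_j[k]$ is such a combination, and it kills every $w_{l,n'}$. So the $z_j[n]$ with $n\geq 1$ commute on $Z$, and their common kernel is $Z_1=Z^{t\g[t]}$.

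These operators are locally nilpotent. Taylor's formula therefore gives a projection
\[
\prod_{j,n}\ \sum_{k\geq0}\frac{(-w_{j,n})^k}{k!}\,z_j[n]^k\colon\ Z\longrightarrow Z_1 .
\]
It does not change the class in $\bar A$, since $\bar w_{j,n}=0$. By Lemma~\ref{lmm:final}, $F$ lies in the image of $M=Z_1\cap A_{\le d}$ for some $d$.

\emph{Step 2: invariance under $G$.} The group $G$ acts semilinearly on the finite-dimensional $K$-space $M$. The matrix coefficients of $g\in G$ depend rationally on $g$. Indeed, this holds for the actions on $V$ and on $JK$, and rewriting products in the basis (i) involves only differential operators with rational coefficients. On $Z_1$ we have $x[0]=\sum f^i(e_i)_{(0)}$, so the isotropy algebra $\fb$ acts on $M$ by zero.

Let $k=K^G$. By Rosenlicht's theorem, after extension of scalars to an algebraic closure of $k$, the field $K$ becomes the function field of a homogeneous space $G/H$. The space $M$ then becomes the space of rational sections of the homogeneous bundle attached to a representation of $H$, and $G$-invariant sections are $H$-invariant vectors. Since $\fb$ acts by zero, this representation factors through the finite group $H/H^\circ$. Taking invariants is thus exact on $M$ and its quotients. It also commutes with the extension of scalars.

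So the invariant $F$ has a preimage $v\in M^G$. This vector is killed by $\g[t]$ and commutes with $JK$. These generate $A$, so $v$ is central.
\end{proof}

\subsection{Clearing denominators}\label{sec:clear}

\begin{proof}[Proof of Proposition~\ref{prp:lift}]
Consider one step $A_i\subset A_{i+1}$ of \eqref{eq:chain}, obtained by localizing the polynomial ring $B$ over $K$. Let $v\in A_{i+1}$ be central in $A_s$. The ideal $I(v)$ of Lemma~\ref{lmm:denominator} is $G$-stable, so its generator $q$ spans a $G$-stable $K$-line.

The ring $B$ embeds equivariantly in $\bar A_i$. The latter is a localization of $S$, and its group of units is $K^\times$. We may therefore rescale $q$ so that $\bar q\in S$ and no irreducible factor of $\bar q$ is invertible in $\bar A_i$. This normalization determines $\bar q$ up to a complex scalar. Hence $\bar q$ is a semi-invariant, and by hypothesis it is an invariant.

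It follows that $q$ is a $G$-invariant element of the function field of the final stage, so it is central in $A_s$. Thus $q_{(-1)}v$ lies in $A_i$ and is still central in $A_s$. A product of such elements $q$ works for finitely many vectors $v$ at once.

By Lemma~\ref{lmm:descent}, there are central elements of $A_s$ with classes $1,H_1,\dots,H_k$. Apply the argument above to all of them, for $i=s-1,\dots,0$. We obtain elements of $\fz$ with classes $P,PH_1,\dots,PH_k$, where $P\in S^\g$ is nonzero. Since $\fz$ is graded by weight, we may replace $P$ by its component of top degree.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Removing the denominator}

Theorem~\ref{thm:main} implies that the obstructions to quantizing a classical invariant are torsion classes. Here we give a condition under which there is no torsion.

\begin{thm}\label{thm:strict}
Suppose that $\g$ has index $r$ and no proper semi-invariants. Suppose also that there are homogeneous $F_1,\dots,F_r\in S^\g$ and a regular point $\xi\in\g^*$ at which the $F_i$ vanish and the $dF_i$ are independent. Then
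\[
\gr\fz=J^{\g[t]}=\CC[\partial^kF_i:1\leq i\leq r,\ k\geq0].
\]
In particular, $\fz$ is a polynomial algebra on $r$ vectors and their derivatives.
\end{thm}

The hypothesis holds for the Takiff algebras of any semisimple Lie algebra \cite{RT}. It also holds for the canonical truncation of any parabolic or biparabolic subalgebra of $\mathfrak{sl}_n$. For the latter, Joseph \cite{Jos} constructs a regular $\xi$ in the null cone and an affine slice through $\xi$ to which the invariants restrict isomorphically.

\begin{lmm}\label{lmm:modP}
Under the hypotheses of the theorem, let $P$ be zero or an irreducible homogeneous invariant. Then every $\g[t]$-invariant of $J/PJ$ is the class of a polynomial in the $\partial^kF_i$.
\end{lmm}

\begin{proof}
We treat $P=0$ first. That case gives $S^\g=\CC[F_1,\dots,F_r]$, so in the other case we may assume that $P$ is a polynomial in the $F_i$. In particular $P(\xi)=0$.

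Since $S/P$ is a domain, $J/PJ$ embeds in its extension to the completed local ring at $\xi$. Use the coordinates of Section~\ref{sec:classical}. An invariant is killed by the $z_j[n]$ for $n\geq0$, which are the derivatives with respect to the $y_j$ and their jets. So it lies in
\[
\big(\CC[[F_1,\dots,F_r]]/P\big)[\partial^kF_i:k\geq1].
\]
We may assume that it is homogeneous. It is then an eigenvector of the Euler derivation, which acts on $\partial^kF_i$ by $\deg F_i>0$. Such an eigenvector is the class of a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
The second equality is the case $P=0$ of the lemma. Write $\delta w$ for the cochain $a\mapsto aw$ on $\g[t]$.

We claim that multiplication by $p$ is injective on $H^1(\g[t],J)$. The irreducible factors $P$ of $p$ are semi-invariants, hence invariants. If $P\omega=\delta\theta$, then $\theta$ is invariant modulo $P$. By the lemma, $\theta=\theta_0+P\theta_1$ with $\theta_0$ invariant, and so $\omega=\delta\theta_1$. This proves the claim.

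Let $\Phi\in J^{\g[t]}$ be homogeneous in weight and degree. Among the vectors $w\in V$ of the same weight with symbol $\Phi$, choose one for which $\delta w$ has the smallest PBW degree $k$. Suppose that $\delta w\ne0$. Then $k<\deg\Phi$, and the degree $k$ part $\omega$ of $\delta w$ is a cocycle with values in $J$.

Let $\pi\in\fz$ have symbol $p$. Multiplication by $\pi$ commutes with $\delta$. Suppose that $w'$ satisfies $\delta w'=\pi^N\delta w$ and has degree greater than $k+N\deg p$. Then the symbol of $w'$ is invariant. By Theorem~\ref{thm:main}, after multiplying $w'$ by a further power of $\pi$ we can cancel its symbol with a central element. This lowers the excess of $\deg w'$ over $k+N\deg p$.

Starting from $w'=w$, we reach after finitely many steps a vector $w'$ of degree at most $k+N\deg p$ with $\delta w'=\pi^N\delta w$. Taking parts of that degree shows that $p^N\omega$ is exact. By the claim, $\omega=\delta\theta$, and we may take $\theta$ of degree $k$ and of the same weight as $w$. Subtracting a lift of $\theta$ from $w$ lowers the degree of $\delta w$, which is a contradiction. Hence $w$ is central.
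\end{proof}

\section{Commuting Hamiltonians}

For a homogeneous $F\in S$ and $\mu\in\g^*$, define the \emph{shifts} $F_{\mu,k}\in\Sym^k(\g)$ by
\[
F(\mu+s\xi)=\sum_k F_{\mu,k}(\xi)\,s^k .
\]
The shifts of invariants generate the Mishchenko--Fomenko subalgebra of $S$. Let $U_\hbar$ be the $\CC[\hbar]$-algebra generated by $\g$ with relations $xy-yx=\hbar[x,y]$.

\begin{thm}\label{thm:vinberg}
Let $\g$ be any algebraic Lie algebra. There is a nonzero $p\in S$ such that the following hold whenever $p(\mu)\neq0$.
\begin{enumerate}
\item There is a commutative subalgebra of $U(\g)$ whose associated graded contains all shifts $F_{\mu,k}$ of all homogeneous semi-invariants $F$.
\item For distinct $a_1,\dots,a_N\in\CC$, there is a commutative $\CC[\hbar]$-subalgebra of $U_\hbar^{\otimes N}$ whose reduction modulo $\hbar$ contains the Gaudin Hamiltonians. These are the coefficients at $u=\infty$ of
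\[
F\Big(\mu+\sum_{i=1}^N\frac{\xi_i}{u-a_i}\Big),
\]
for all semi-invariants $F$.
\end{enumerate}
If $\g_\Lambda$ satisfies the hypotheses of Theorem~\ref{thm:strict}, one may take $p=1$.
\end{thm}

\begin{proof}
By Remark~\ref{rmk:trunc} we may replace $\g$ by $\g_\Lambda$. Take $p$ from Theorem~\ref{thm:main}, or $p=1$ under the hypotheses of Theorem~\ref{thm:strict}.

Identify $V$ with $U(t^{-1}\g[t^{-1}])$. For $v\in\fz$, the operator $v_{(-1)}$ commutes with all currents, so it is right multiplication by $v$. Hence $\fz$ is a commutative subalgebra of $U(t^{-1}\g[t^{-1}])$. Following \cite{Ryb,FFT}, define a homomorphism $\rho_u$ from this enveloping algebra to $U_\hbar^{\otimes N}[\hbar^{-1}]$ by
\[
\rho_u(xt^{-n})=\hbar^{-1}\Big(\delta_{n,1}\,\mu(x)+\sum_{i}\frac{x^{(i)}}{(u-a_i)^n}\Big).
\]
We have $\rho_u(\partial v)=-\frac{d}{du}\rho_u(v)$, and $\fz$ is stable under $\partial$. So for $v,w\in\fz$, every $u$-derivative of $\rho_u(v)$ commutes with $\rho_u(w)$. By Taylor expansion, $\rho_{u'}(v)$ commutes with $\rho_u(w)$ for all $u,u'$.

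For $v\in\fz$ of weight $d$, put $Q_v(u)=\hbar^d\rho_u(v)\in U_\hbar^{\otimes N}[[u^{-1}]]$. The coefficients of all these series generate a commutative algebra $\mathcal C$. A monomial of weight $d$ has at most $d$ factors, with equality only if every factor is of the form $xt^{-1}$. Therefore
\[
Q_v(u)\equiv\bar v\Big(\mu+\sum_i\frac{\xi_i}{u-a_i}\Big)\pmod\hbar,\qquad Q_v(\infty)=\bar v(\mu).
\]

Let $F\in S^\g$ be homogeneous. Choose homogeneous $\pi,v\in\fz$ with $\bar\pi=p$ and $\bar v=p^nF$. Since $p(\mu)\neq0$, the series $Q_\pi(u)$ is invertible in $\mathcal C[[u^{-1}]]$. The coefficients of $Q_v(u)Q_\pi(u)^{-n}$ lie in $\mathcal C$ and reduce to the Gaudin Hamiltonians of $F$. This proves (2).

For (1), take $N=1$ and $a_1=0$. The coefficient of $u^{-k}$ in each of these series is then homogeneous of degree $k$, where $\g$ and $\hbar$ both have degree one. Setting $\hbar=1$ gives commuting elements of $U(\g)$ with symbols $F_{\mu,k}$.
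\end{proof}

\subsection{What is not proved here}

We do not know whether the denominator in Theorem~\ref{thm:main} is ever necessary. The equality $\gr\fz=J^{\g[t]}$ remains open outside the range of Theorem~\ref{thm:strict} and the earlier results cited above. Algebraicity of $\g$ is used in Section~\ref{sec:proof}, and we make no claim without it.

It is natural to expect an analog of Theorem~\ref{thm:main} for the higher cohomology $H^*(\g[t],V)$, which for simple $\g$ was computed by Frenkel and Teleman \cite{FT}. In the field theory, this would account for the local operators that involve the ghost as well as $\beta$.

\end{document}
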